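# Global Convergence of EM at the Sharp Rate for Over-Specified Gaussian Mixtures with Unknown Covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Expectation-Maximization (EM) algorithm when a mixture of $k$ Gaussians, with unknown weights, means and covariance, is fitted to $n$ samples from one Gaussian in $\mathbb R^d$. For an arbitrary shared covariance matrix, we prove that from every initialization the error after $t$ steps is at most of order $t^{-1/(4k-2)}+(d/n)^{1/(4k)}$. There are no logarithmic factors, and the constant depends only on $k$. In fixed dimension, the same rate holds when each component has its own covariance, subject to a variance floor. We also give matching lower bounds for the EM iterates. Dwivedi et al. obtained the exponent $1/8$, up to an arbitrarily small loss, for two symmetric components on the line and a local initialization. Our proof compares each EM step with a short step of the Ornstein–Uhlenbeck flow.

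## 1 Introduction

The number of components in a mixture is rarely known, and a common precaution is to fit too many. The parameters then become hard to estimate, and EM becomes slow. Both effects are strongest when the covariances are unknown, because spreading the means can be offset by shrinking the variances. We determine the size of these effects, for any number of fitted components, when the data come from one Gaussian.

### 1.1 Background and past work

On the statistical side, Ho and Nguyen [10] tied the rate of maximum likelihood to a system of polynomial equations, whose exact order was recently found by Zhang and Zhang [20]. For $k$ components with a shared unknown variance, Wu and Yang [17] proved the minimax rate $n^{-1/(4k)}$. Bui [5] extended it to $(d/n)^{1/(4k)}$ for a shared covariance matrix, using a computationally unrestricted estimator.

Less is known about EM. Local guarantees are available for separated components [1, 2]. With known variance, the symmetric two-component fit was analyzed without separation in [6, 18]. Xu, Fazel and Du [19] proved global convergence of population gradient EM for $k$ components fitted to one Gaussian, with fixed weights and known covariances. Zhou et al. [21] treat separated mixtures as the truth, again with known covariances.

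The closest work is that of Dwivedi, Khamaru, Ho, Wainwright, Jordan and Yu [7]. They fit $\frac12\mathcal N(\theta,\sigma^2)+\frac12\mathcal N(-\theta,\sigma^2)$ to $\mathcal N(0,1)$ data. If $|\theta^0|\in[cn^{-1/12+b},1/10]$, they show that EM reaches error $n^{-1/8+b}$ in $n^{3/4-6b}$ steps, up to logarithmic factors, for any small $b>0$. They also treat spherical covariances in $d\ge2$, and leave general covariances and additional components open. Later work with unknown variance gives a faster algorithm for their model [15] and treats unbalanced two-component fits [4]. We know of no earlier global rate for over-specified EM with $k\ge3$ and unknown covariance.

### 1.2 Some illustrative examples

**Quadrature mixtures.** Let $(w_j,x_j)_{j\le k}$ be the Gauss–Hermite rule, that is, the $k$-point law that shares its first $2k-1$ moments with $\mathcal N(0,1)$. For small $\omega\ge0$, let $\eta^\omega$ be the parameter of
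$$P^\omega=\sum_{j=1}^k w_j\,\mathcal N\big(\omega x_j\mathbf e_1,\;I-\omega^2\mathbf e_1\mathbf e_1^\top\big).\tag{1}$$
This family underlies the lower bounds in [5, 17, 20]. Its parameter error is of order $\omega$, while its divergence from $\mathcal N(0,I)$ is $O(\omega^{4k})$. Heuristically, EM moves $\omega$ by about $\omega^{4k-1}$ per step, until $\omega^{4k}$ reaches $d/n$. This suggests the two exponents in our theorems.

**Light components.** One M-step can place a component of weight about $1/n$ at a data point, at distance about $\sqrt d$ from the origin. A global analysis therefore cannot assume bounded means or weights bounded below.

### 1.3 Our contributions

**Shared covariance.** For all $k$ and $d$, EM reaches error of order $(d/n)^{1/(4k)}$ within order $(n/d)^{1-1/(2k)}$ steps, from every initialization. In the univariate model of [7], this removes the loss $n^b$, the logarithms and the condition on the starting point.

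**Separate covariances.** The same exponents hold in fixed dimension when each component has its own covariance, subject to a floor.

**Lower bounds.** The exponent of $t$ is optimal for all these fits. The exponent of $n$ is optimal for the shared and symmetric fits, however long EM is run.

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $Pf=\int f\,dP$. The standard Gaussian law is $\gamma$, with density $\phi$. The Hellinger distance $H(p,q)=\|\sqrt p-\sqrt q\|_{L^2}$ satisfies $H^2\le\mathrm{KL}$. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $k$. For the separate fit they may also depend on $d$ and $\lambda$.

### 1.4 EM updates

Let $k\ge2$ and $n>d$. A parameter $\eta=(\pi_j,\mu_j,\Sigma_j)_{j\le k}$ has positive weights and positive definite covariances. Let $N_j$ be the density of $\mathcal N(\mu_j,\Sigma_j)$, and put $p=\sum_j\pi_jN_j$ and $q_j=\pi_jN_j/p$. Let $P_n$ be the empirical law of the data, with mean $\bar X$ and covariance $S$. EM computes
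$$\pi_j'=P_nq_j,\qquad \mu_j'=\frac{P_n[q_jx]}{\pi_j'},\qquad C_j=\frac{P_n[q_j(x-\mu_j')(x-\mu_j')^\top]}{\pi_j'} .$$
We consider three fits.

- **Shared.** All $\Sigma_j$ equal one matrix $\Sigma$, and $\Sigma'=\sum_j\pi_j'C_j$.
- **Separate.** We fix $\lambda\in(0,1)$ and require $\Sigma_j\succeq\lambda S$, since the likelihood is otherwise unbounded. The M-step obtains $S^{-1/2}\Sigma_j'S^{-1/2}$ from $S^{-1/2}C_jS^{-1/2}$ by raising every eigenvalue below $\lambda$ to $\lambda$.
- **Symmetric.** The model is $\frac12\mathcal N(\theta,\Sigma)+\frac12\mathcal N(-\theta,\Sigma)$, with updates $\theta'=P_n[x\tanh(x^\top\Sigma^{-1}\theta)]$ and $\Sigma'=P_n[xx^\top]-\theta'\theta'^\top$. For $d=1$ this is the algorithm of [7].

The symmetric fit is the shared fit with $k=2$, run on the sample $\{\pm X_i\}$ from a symmetric start. We treat it in this way, so that for this fit $\bar X=0$ and $S=P_n[xx^\top]$.

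**Organization.** Section 2 states the results, Section 3 explains the analysis, and Section 4 lists what remains open. The proofs are in the appendices.

## 2 Main results

By equivariance of the updates, we take $X_1,\dots,X_n$ i.i.d. $\mathcal N(0,I_d)$. Initializations may depend on the data. We measure error by
$$\mathcal E(\eta)^2=\sum_j\pi_j\big(|\mu_j|^2+\|\Sigma_j^{1/2}-I\|^2\big).$$

### 2.1 Results for a shared covariance

**Theorem 1.** *Consider the shared fit, or the symmetric fit with $k=2$. Let $d\le u\le n$. With probability at least $1-e^{-u}$, for every initialization and every $t\ge1$,*
$$\Big(\sum_j\pi_j^t|\mu_j^t|^2\Big)^{1/2}+\|\Sigma^t-I\|^{1/2}\;\le\;C_k\Big[t^{-\frac1{4k-2}}+\Big(\frac un\Big)^{\frac1{4k}}\Big].$$

See Appendix A.1 for the proof. For the symmetric fit with $d=1$, taking $u=\log(e/\delta)$ gives
$$|\theta^t|\lesssim t^{-1/6}+\big(\log(e/\delta)/n\big)^{1/8},$$
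which sharpens Theorem 1 of [7]. In general, the final accuracies for the means and the covariance have the same orders as the minimax rates in [5]. Those rates are worst-case over all true mixtures, so they do not by themselves prove sharpness here. Section 2.3 addresses that question.

### 2.2 Results for separate covariances

**Theorem 2.** *Consider the separate fit, and let $d\le u\le n$. With probability at least $1-e^{-u}$, for every initialization and every $t\ge1$,*
$$\mathcal E(\eta^t)\le C_{k,d,\lambda}\Big[t^{-\frac1{4k-2}}+\Big(\frac un\Big)^{\frac1{4k}}\Big].$$

See Appendix A.1 for the proof. The Wasserstein error $\sum_j\pi_j(|\mu_j|+\|\Sigma_j-I\|_{\mathrm F})$ used in the simulations of [7] is $O(\mathcal E+\mathcal E^2)$, so it obeys the same bound. For $k=3$ and $d=1$, those simulations give the slope $-0.09$, close to our exponent $-1/12$.

### 2.3 Matching lower bounds

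**Theorem 3.** *Let $d\le u\le cn$.*

*(a) For each of the three fits, the following holds with probability at least $1-e^{-u}$. For every $1\le t\le c(n/u)^{1-1/(2k)}$, some initialization has $\mathcal E(\eta^t)\ge c\,t^{-1/(4k-2)}$.*

*(b) For the shared and symmetric fits, with probability at least $e^{-Cu}$, some initialization has $\inf_t\mathcal E(\eta^t)\ge c(u/n)^{1/(4k)}$.*

*(c) For the symmetric fit, with probability at least $1-Ce^{-cd}$, some initialization has $\inf_t\mathcal E(\eta^t)\ge c(d/n)^{1/8}$.*

See Appendix B for the proof. Part (b) matches the tail bound of Theorem 1. For fixed $d$, it shows that the error $n^{-1/(4k)}$ can persist forever with probability bounded away from zero.

## 3 Analysis of EM

### 3.1 Proof outline

Let $\nu$ be the empirical law of the whitened points $S^{-1/2}(X_i-\bar X)$. It has mean $0$ and covariance $I$. From now on, parameters are expressed in these coordinates. Put $m=\min(k,d)$ for the shared fit and $m=d$ for the separate fit.

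We say that $\nu$ is **$\varepsilon$-close** to a law $P$ if the following two conditions hold.

- **(C1)** For every set $A=\{z:U^\top z\in B\}$, where $U\in\mathbb R^{d\times m}$ has orthonormal columns and $B$ is a product of intervals,
$$|\nu(A)-P(A)|\le\varepsilon\sqrt{P(A)\log(e/P(A))}+\varepsilon^2\log(1/\varepsilon).$$
- **(C2)** For every unit vector $v$ and every $q:\mathbb R^d\to[0,1]$, with $w=\nu q$,
$$\nu[q\langle v,z\rangle^2]\le\varepsilon^2+C_0\,w\log(e/w).$$

Here $C_0$ is a fixed large constant. We always take $\varepsilon\le\varepsilon_0$ and $\omega\le\omega_0$ for small constants $\varepsilon_0,\omega_0$. Closeness is preserved when $\varepsilon$ increases.

**Lemma 1.** *Let the data be i.i.d. from $P^\omega$, where $P^0=\gamma$, and let $d\le u\le n$. With probability at least $1-e^{-u}$, we have $|\bar X|+\|S-I\|\lesssim\sqrt{u/n}$ and, if $u\le cn$, the law $\nu$ is $C\sqrt{u/n}$-close to $P^\omega$.*

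The proof is in Appendix C.1. The rest of the upper bound is deterministic. Define
$$h=\log(p/\phi),\qquad F=-\gamma h=\mathrm{KL}(\gamma\|p),\qquad\Lambda=-\nu h,\qquad\Phi=F+\varepsilon^2,$$
$$\rho_j=|\mu_j|+\|\Sigma_j-I\|^{1/2},\qquad R=\max_j\rho_j,\qquad e_j=H(N_j,\phi),\qquad r^2=\sum_j\pi_je_j^2 .$$
The next iterate $\eta'$ maximizes $Q(\tilde\eta)=\nu\big[\sum_jq_j\log(\tilde\pi_j\tilde N_j)\big]$ over the model. Its **gain** is $g=Q(\eta')-Q(\eta)$. Primes always refer to $\eta'$.

A parameter is **admissible** if it is the output of an M-step or equals some $\eta^\omega$. It is **clustered** if $R^{8k}\le\Phi$, and **spread** otherwise. We write $a\lessapprox b$ if $a\le C_\tau\varepsilon^{-\tau}b$ for every $\tau>0$, and we set $\beta=1/(2k-2)$.

**Lemma 2.** *Let $\nu$ be $\varepsilon$-close to $\gamma$, and let $\eta$ be admissible. Then*
$$\Lambda\lesssim1,\qquad\Lambda-\Lambda'\ge g\ge0,\qquad|r'-r|\le2\sqrt g,\qquad r\lesssim\mathcal E.$$

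*(a) If $\eta$ is clustered, then $\mathcal E\asymp r\lesssim\Phi^{1/(4k)}$ and $|\Lambda-F|\lesssim\varepsilon\sqrt\Phi$. There is a constant $A_0\ge1$ such that, if also $\Lambda\ge A_0\varepsilon^2$, then $g\gtrsim\Lambda^2/r^2$.*

*(b) If $\eta$ is spread, then $\mathcal E\lessapprox\Phi^{(1+\beta)/(4k)}$ and $|\Lambda-F|\lessapprox\varepsilon\sqrt\Phi$. If also $\Lambda\ge\varepsilon^{2-\tau}$, where $\tau>0$ is fixed and $\varepsilon\le\varepsilon_0(\tau)$, then $g\gtrapprox\min(\Lambda,\Lambda^2/r^2)$.*

The proof is in Appendix A.2. The main idea is that the Ornstein–Uhlenbeck flow preserves the model. It moves the parameters in the direction $\dot\mu_j=-\mu_j$, $\dot\Sigma_j=2(I-\Sigma_j)$, and decreases $F$ at the rate $\gamma|\nabla h|^2$. The M-step gains at least as much as a short step in this direction. For known identity covariances, this identity is the gradient projection formula of Xu, Fazel and Du [19], who also use the likelihood as a Lyapunov function.

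### 3.2 A sub-optimal analysis

If we ignore factors $\varepsilon^{-\tau}$, Lemma 2 gives $\Lambda'\le\Lambda-c\Lambda^{2-1/(2k)}$ until $\Lambda$ is about $\varepsilon^2$. This yields the right exponents with an arbitrarily small loss. One should not expect to remove the loss by better uniform concentration, because light, distant components make the likelihood ratio statistic diverge [9].

### 3.3 A two-regime analysis for sharp rates

In the clustered regime, $h$ is a polynomial up to a negligible remainder, and no logarithm is lost. In the spread regime, one component is too far away to take part in the moment cancellation. The error then gains a factor $1+\beta$ in the exponent, which pays for the loss. To pass between the regimes, we show that a clustered iterate can increase $r$ only by a bounded power of the factor by which it decreases $\Lambda$. This is a version of Łojasiewicz's argument for the length of a gradient trajectory.

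## 4 Discussion

Several questions remain. Our constants are not explicit in $k$. For separate covariances, we do not track the dimension or remove the floor, and our lower bound covers only the time range of Theorem 3(a). For general $k$ and growing $d$, we show that the error $(d/n)^{1/(4k)}$ persists forever only with probability $e^{-Cd}$. Fits with fixed unequal weights are not covered. Finally, if the truth has several components, some condition on the initialization is necessary: identical components never separate, and bad local maxima exist [11].

## A Proofs of main results

### A.1 Proof of Theorems 1 and 2

We first prove that, if $\nu$ is $\varepsilon$-close to $\gamma$, then
$$\mathcal E(\eta^t)\lesssim\varepsilon^{1/(2k)}\qquad\text{for all }t\ge C\varepsilon^{-2+1/k}.\tag{2}$$
Fix a small $\tau>0$, chosen below. Call a time $t\ge1$ *settled* if either $\eta^t$ is clustered and $\Lambda_t\le A_0\varepsilon^2$, or $\eta^t$ is spread and $\Lambda_t\le\varepsilon^{2-\tau}$. We may assume $A_0\varepsilon^2\le\varepsilon^{2-\tau}$. By Lemma 2,
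$$\Phi\lesssim\Lambda_++\varepsilon^2\ \ \text{(clustered)},\qquad\Phi\lesssim\Lambda_++\varepsilon^{2-\tau}\ \ \text{(spread)}.\tag{3}$$

**Few times are unsettled.** At an unsettled time, $\Phi\lesssim\Lambda$. Hence $g\gtrsim\Lambda^{2-1/(2k)}$ in the clustered case, and $g\gtrapprox\Lambda^{2-(1+\beta)/(2k)}$ in the spread case. At most $1+x/y$ times satisfy both $\Lambda_t\in(x,2x]$ and $g_t\ge y$.

Sum over dyadic $x\in[\varepsilon^2,C]$. The number of unsettled clustered times is $\lesssim\varepsilon^{-2+1/k}$. The number of unsettled spread times is $\lessapprox\varepsilon^{-2+(1+\beta)/k}$, which is of smaller order. So for every $t$ in (2) there is a last settled time $s\le t$.

**The case $s=t$.** By (3) and Lemma 2, either $\mathcal E_t\lesssim\varepsilon^{1/(2k)}$ or $\mathcal E_t\lessapprox\varepsilon^{\kappa}$, where $\kappa=(2-\tau)(1+\beta)/(4k)$.

**The case $s<t$.** The times $s+1,\dots,t$ are unsettled and have $\Lambda\le\varepsilon^{2-\tau}$. They are therefore clustered, with $\Lambda>A_0\varepsilon^2$. Since $\Lambda_s\ge\Lambda_t$, the iterate $\eta^s$ must be spread. Also $g_s\le\Lambda_s-\Lambda_{s+1}\le\varepsilon^{2-\tau}$, so
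$$r_{s+1}\le r_s+2\sqrt{g_s}\lessapprox\varepsilon^\kappa .$$
For $s<i<t$, Lemma 2(a) gives $\sqrt{g_i}\lesssim r_ig_i/\Lambda_i$. Thus, for a constant $C_1$ independent of $\tau$,
$$r_{i+1}\le r_i\Big(1+C_1\frac{\Lambda_i-\Lambda_{i+1}}{\Lambda_i}\Big)\le r_i\Big(\frac{\Lambda_i}{\Lambda_{i+1}}\Big)^{C_1}.$$
Multiplying these bounds gives $\mathcal E_t\asymp r_t\lessapprox\varepsilon^{\kappa-C_1\tau}$. Choose $\tau$ so that $\kappa-C_1\tau>1/(2k)$. This proves (2).

**Conclusion.** On the event of Lemma 1, apply (2) with $\varepsilon=C\max\{\sqrt{u/n},\,t^{-k/(2k-1)}\}$. If this exceeds $\varepsilon_0$, the desired bound is trivial, because every M-step output satisfies $\sum_j\pi_j(|\mu_j|^2+\|\Sigma_j\|)\lesssim1$ (see Appendix C.2).

Undoing the whitening maps $\mu_j$ to $\bar X+S^{1/2}\mu_j$. It multiplies each eigenvalue of $\Sigma_j$ by a factor between the extreme eigenvalues of $S$. It therefore changes $\mathcal E$ by $O(\sqrt{u/n})$, and Theorem 2 follows.

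For the shared fit, in whitened coordinates,
$$\Sigma=I-\sum_j\pi_j\mu_j\mu_j^\top.\tag{4}$$
Hence $\|\Sigma-I\|\le\mathcal E^2$. Undoing the whitening changes $\|\Sigma-I\|$ by $O(\sqrt{u/n})$, and Theorem 1 follows. ∎

### A.2 Proof of Lemma 2

Put $T=(\log(1/\varepsilon))^{2/3}$. Then $e^{CT}\lessapprox1$, while $e^{-cT^2}$ is eventually smaller than every power of $\varepsilon$. Condition (C2) implies
$$\nu\big[\langle v,z\rangle^2\,\mathbf 1\{|\langle v,z\rangle|>T\}\big]\le2\varepsilon^2\qquad\text{for all unit }v.\tag{5}$$
To see this, let $x$ be the left side and $w$ the mass of the event. If $w\le\varepsilon^3$, apply (C2) directly. Otherwise $C_0\log(e/w)\le T^2/2$, so $x\le\varepsilon^2+T^2w/2\le\varepsilon^2+x/2$.

For an admissible parameter, there is an $m$-dimensional subspace $V$ containing all $\mu_j$ such that every $\Sigma_j$ is the identity on $V^\perp$. For the shared fit this follows from (4). The functions $h$ and $q_j$ depend only on the projection onto $V$. We therefore work on $V\cong\mathbb R^m$, and put $y_j=\Sigma_j^{-1/2}(z-\mu_j)$.

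We use three lemmas proved in Appendix C. Their constants may depend on the order of a derivative or moment.

**Lemma 3.** *Under the hypotheses of Lemma 2:*

1. *$\Sigma_j\succeq cI$ and $\int|z|^2p\lesssim1$.*
2. *$\pi_j\lessapprox\phi(\mu_j)+\varepsilon^2$. If $\rho_j>3T$, then $\pi_j\rho_j^2\lesssim\varepsilon^2$.*
3. *$q_j\lesssim e^{C|z|^2-|y_j|^2/2}$ and $|h|\lesssim1+|z|^2$. For $l\ge1$, $q_j|y_j|^l+|\nabla^lh|\lesssim(1+|z|)^l$.*
4. *If $R\lesssim1$, then $|\nabla^lh|\lesssim(\sqrt F+R^{8k})(1+|z|)^C$ for $0\le l\le m+2$.*

For $x\in\mathbb Z^m$, let $B_x=x+[-1,1]^m$. Let $\|f\|_{l,x}$ be the $L^2$ Sobolev norm of order $l$ on $B_x$.

**Lemma 4.** *Let $\nu$ be $\varepsilon$-close to $P=P^\omega$. Let $f$ be a smooth function of the projection onto an $m$-dimensional subspace, with $|f|\lesssim1+|z|^2$ there. Then*
$$|\nu f-Pf|\lesssim\varepsilon^2+\sum_{|x|_\infty\le T+1}\Big(\varepsilon\sqrt{P(B_x)\log\tfrac e{P(B_x)}}+\varepsilon^2T^2\Big)\|f\|_{m,x}.\tag{6}$$
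*If in addition $|\nabla^lf|\lesssim a(1+|z|)^C$ for $0\le l\le m$, then $|\nu f-Pf|\lesssim\varepsilon a+\varepsilon^2$.*

**Lemma 5.** *For every mixture of $k$ Gaussians on $\mathbb R^m$, with $\sigma^2=\sum_j\pi_j\rho_j^2$,*
$$\sigma^{2k-2}R^2\lesssim(1+R)^{4k}H(p,\phi).$$

**Step 1: elementary bounds.** Lemma 3(3) gives $|\Lambda|+F\lesssim1$. In particular, a clustered parameter has $R\lesssim1$.

The Hellinger affinity of $N_j$ and $\phi$ is
$$\det(\Sigma_j)^{1/4}\det\big(\tfrac{I+\Sigma_j}2\big)^{-1/2}\exp\big(-\tfrac14\mu_j^\top(I+\Sigma_j)^{-1}\mu_j\big).$$
It follows that $e_j\asymp\min(1,|\mu_j|+\|\Sigma_j-I\|)$. Hence $r\lesssim\mathcal E\le\sigma$, and $r\asymp\mathcal E$ when $R\lesssim1$.

The bound $\Lambda-\Lambda'\ge g$ is the usual EM inequality. We also need the following standard fact (see, e.g., [8]):
$$g\ge\mathrm{KL}(\pi'\|\pi)+\sum_j\pi_j'\,\mathrm{KL}(N_j'\|N_j).\tag{7}$$
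Indeed, the joint laws of label and observation form an exponential family. In its natural parameter $\vartheta$, the model is a convex set and $Q(\vartheta)=\langle\vartheta,\bar t\rangle-\psi(\vartheta)$, with $\psi$ the log-partition function. So $g$ equals the right side of (7) plus $\langle\nabla Q(\vartheta'),\vartheta'-\vartheta\rangle$. The last term is nonnegative by optimality of $\vartheta'$.

Now $r$ is the Hellinger distance between the joint law and $\pi\otimes\gamma$. The triangle inequality and (7) give $|r'-r|\le2\sqrt g$. Since $e_j^2\le2$ and $H(\pi,\pi')^2\le g$, we also have
$$\sum_j\pi_j'e_j^2\lesssim r^2+g.\tag{8}$$

**Step 2: the parameter error.** In the clustered case, $\sigma\le R\lesssim1$. Lemma 5 then gives $\sigma^{2k}\lesssim\sqrt F$, as required.

In the spread case, replace each component with $\rho_j>3T$ by $\mathcal N(v,I)$, for a unit vector $v\in V$. Mark the resulting quantities with a circle. By Lemma 3(2),
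$$H(p^\circ,\phi)\lesssim\sqrt\Phi,\qquad\sigma^2\le(\sigma^\circ)^2+C\varepsilon^2,\qquad3T\ge R^\circ\ge\min(R,1)\gtrsim\Phi^{1/(8k)}.$$
Lemma 5 gives $(\sigma^\circ)^{2k-2}\lessapprox\Phi^{1/2-1/(4k)}$. Therefore $\mathcal E^{4k}\le\sigma^{4k}\lessapprox\Phi^{1+\beta}$.

**Step 3: the sampling error.** Define
$$G=\Delta h-z\cdot\nabla h+|\nabla h|^2,\qquad W=\nu G,\qquad J=\gamma G=\gamma|\nabla h|^2.$$
The last equality is Gaussian integration by parts. By Lemma 3(3), $|G|\lesssim1+|z|^2$. The Gaussian Poincaré inequality gives
$$\gamma(h+F)^2\le J.\tag{9}$$

In the clustered case, Lemma 3(4) and Lemma 4 give
$$|\Lambda-F|+|W-J|\lesssim\varepsilon\sqrt\Phi.\tag{10}$$

In general, we use the Sobolev interpolation inequality
$$\|f\|_{l,x}\le C_{l,L}\big(M^l\|f\|_{0,x}+M^{l-L}\|f\|_{L,x}\big)\qquad(M\ge1,\ L>l).$$
Take $M$ to be a small power of $1/\varepsilon$, and then take $L$ large. On the cubes in (6), Lemma 3(3) yields $\|f\|_{m+2,x}\lessapprox\|f\|_{0,x}+\varepsilon$ for $f=h$ and for $f=h+F$. On the same cubes,
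$$\|G\|_{m,x}\lessapprox\|h+F\|_{m+2,x},\qquad|h|\lesssim T^2,\qquad\gamma(B_x)\log\tfrac e{\gamma(B_x)}\lessapprox\min_{B_x}\phi.$$
Since $F=\gamma[e^h-1-h]$ and $e^h-1-h\gtrsim h^2/(1+|h|)$, we have $(\min_{B_x}\phi)\|h\|_{0,x}^2\lessapprox F$. By (9), $(\min_{B_x}\phi)\|h+F\|_{0,x}^2\le J$. There are $O(T^m)$ cubes, so (6) gives
$$|\Lambda-F|\lessapprox\varepsilon\sqrt\Phi,\qquad|W-J|\lessapprox\varepsilon\sqrt J+\varepsilon^2.\tag{11}$$

**Step 4: comparing $F$ and $J$.** We show that
$$F\lesssim J+\varepsilon^2\ \ \text{(clustered)},\qquad F\lessapprox J+\varepsilon^2\ \ \text{(always)}.\tag{12}$$

Suppose first that $F\ge c_0$, for a fixed $c_0>0$. By Lemma 3(1), a ball of bounded radius has $p$-mass at least $e^{-c_0/2}$. At some point of this ball, $h\ge-c_0/2$. The gradient bound then gives $h+F\ge c_0/4$ on a small ball of fixed radius around that point. By (9), $J\gtrsim1\gtrsim F$.

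We may thus assume that $F$ is small. On $\{h\le\log3k\}$ we have $e^h-1-h\lesssim h^2$, and $\gamma h^2\le J+F^2$. After absorbing $F^2$,
$$F\lesssim J+p(h>\log3k).$$

In the clustered case, $h\le\max_j\log(N_j/\phi)\lesssim R(1+|z|^2)$. Markov's inequality with exponent $16k$ gives $p(h>\log3k)\lesssim R^{16k}\le\Phi^2$. This proves the first bound in (12).

In general, put $E_j=\{\pi_jN_j\ge3\phi\}$. Considering the largest component at each point gives
$$p(h>\log3k)\le k\sum_j\int_{E_j}\pi_jN_j.$$
A term with $\rho_j>3T$ is $O(\varepsilon^2)$. For any other $j$ with $E_j\ne\emptyset$, let $z_0$ maximize $N_j$ on $E_j$. Then either $\pi_jN_j(z_0)=3\phi(z_0)$ or $z_0=\mu_j$. In both cases, Lemma 3(1,2) gives $\pi_jN_j(z_0)\lessapprox\phi(z_0)+\varepsilon^2$. The density $N_j$ has mass at most $\varepsilon^2$ outside the ball of radius $CT^2$. Hence
$$\int_{E_j}\pi_jN_j\lessapprox\phi(z_0)+\varepsilon^2.$$
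If $|z_0|>T$, then $\phi(z_0)\le\varepsilon^2$. Otherwise, on a ball of radius $c/T$ around $z_0$, we have $h\ge\log2$ and $\phi\asymp\phi(z_0)$. Then (9) gives $\phi(z_0)\lesssim T^mJ$. This proves (12).

**Step 5: the gain.** For $0\le s\le1/4$, let $\eta_s$ have the same weights as $\eta$, and
$$\mu_j(s)=(1-s)\mu_j,\qquad\Sigma_j(s)=(1-2s)\Sigma_j+2sI.$$
This path stays in the model. At $s=0$, each component density satisfies $\partial_sN=\Delta N+\operatorname{div}(zN)$. Hence $\partial_s\log p=G$ at $s=0$, and $\frac d{ds}Q(\eta_s)|_{s=0}=W$.

For one component, put
$$A=\Sigma(s)^{-1/2}\dot\Sigma\,\Sigma(s)^{-1/2},\qquad b=\Sigma(s)^{-1/2}\dot\mu,\qquad y=\Sigma(s)^{-1/2}(z-\mu(s)).$$
Differentiating twice gives $\partial_s^2\log N=\frac12\operatorname{tr}A^2-|b+Ay|^2$. Because $\Sigma_j(s)\succeq\Sigma_j/2\succeq cI$, we have $\|A\|\lesssim\alpha_j:=\min(1,\|\Sigma_j-I\|)$. Therefore
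$$g\ge Q(\eta_s)-Q(\eta)\ge sW-Cs^2K,\qquad K:=\sum_j\nu\Big[q_j\big(|\Sigma_j^{-1/2}\mu_j|^2+\alpha_j^2|y_j|^2\big)\Big].$$
Optimizing over $s$ gives
$$g\gtrsim\min(W,\,W^2/K)\qquad\text{whenever }W>0.\tag{13}$$

We claim that
$$K\lesssim r^2+g\ \ \text{(clustered)},\qquad K\lessapprox r^2+g+\varepsilon^2\ \ \text{(always)}.\tag{14}$$

In the clustered case, $|\Sigma_j^{-1/2}\mu_j|\lesssim e_j$, so (8) handles the first term of $K$. For the second term there are two cases.

- For the shared fit, all $\alpha_j$ are equal and are $\lesssim\min_je_j\le r$. Also $\sum_j\nu[q_j|y_j|^2]\lesssim1$ by Lemma 3(3).
- For the separate fit, $C_j\preceq\Sigma_j'$. The entropy inequality applied to $|y_j|^2/4$ gives
$$\nu[q_j|y_j|^2]\le\pi_j'\int|y_j|^2N_j'\lesssim\pi_j'\big(1+\mathrm{KL}(N_j'\|N_j)\big).$$
Now use $\alpha_j\lesssim e_j$, (7) and (8).

In general, $|\Sigma_j^{-1/2}\mu_j|\lesssim\min(|\mu_j|,|z|+|y_j|)$. Hence $K\lesssim\sum_je_j^2\,\nu[q_j(1+|z|^2+|y_j|^2)]$. By Lemma 3(3), the integrand is $\lesssim T^2q_j+\varepsilon^2$ on $\{|z|_\infty\le T\}$, and $\lesssim|z|^2$ elsewhere. Now (5) and (8) give (14).

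**Step 6: conclusion.** Let $\eta$ be clustered, with $\Lambda\ge A_0\varepsilon^2$ and $A_0$ large. By (10) and (12), $\Lambda\asymp F\lesssim J\asymp W$. By (13) and (14), $g\gtrsim\min(\Lambda,\Lambda^2/r^2)$. Convexity gives $F\le\sum_j\pi_j\mathrm{KL}(\phi\|N_j)\lesssim r^2$. Thus $g\gtrsim\Lambda^2/r^2$, which completes (a).

Now let $\Lambda\ge\varepsilon^{2-\tau}$, with $\varepsilon$ small. By (11), $\Lambda\asymp F$. By (12), $J\gtrapprox\Lambda$, and then (11) gives $W\ge J/2$. Finally, (13) and (14) give $g\gtrapprox\min(\Lambda,\Lambda^2/r^2,\Lambda^2/\varepsilon^2)$. Since $\Lambda\ge\varepsilon^2$, this completes (b). ∎

## B Lower bounds

We prove Theorem 3 in whitened coordinates. Undoing the whitening changes $\mathcal E$ by $O(\sqrt{u/n})$, which is negligible in each part.

### B.1 EM started at a quadrature mixture

Let $h^\omega$ be the function $h$ of $P^\omega$, and let $\mathrm{He}_l$ denote the Hermite polynomials. Mehler's formula and exactness of the quadrature give
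$$e^{h^\omega}-1=\sum_{l\ge2k}\frac{\omega^l}{l!}\Big(\sum_jw_j\mathrm{He}_l(x_j)\Big)\mathrm{He}_l(z_1).$$
The classical bounds $|\mathrm{He}_l(x)|\lesssim\sqrt{l!}\,e^{x^2/4}$ and $\|\mathrm{He}_l\|_{L^4(\gamma)}\le3^{l/2}\sqrt{l!}$ imply $\|e^{h^\omega}-1\|_{L^4(\gamma)}\lesssim\omega^{2k}$. Jensen's inequality gives $h^\omega\ge-C\omega^2(1+z_1^2)$. Therefore
$$\chi^2(P^\omega\|\gamma)\lesssim\omega^{4k},\qquad F(\eta^\omega)\le\gamma\big[(e^{h^\omega}-1)^2e^{-h^\omega}\big]\lesssim\omega^{4k}.\tag{15}$$

Suppose that $\nu$ is $\varepsilon$-close to $\gamma$, with $\varepsilon\asymp\omega^{2k}$, and start EM at $\eta^\omega$. For small $\omega$ this parameter is clustered, with $r_0\asymp\omega$ and $\Lambda_0\lesssim\varepsilon^2$. Since $\Lambda_t$ decreases, Lemma 2 gives the following.

- Every iterate has $\Phi_t+|\Lambda_t|+g_t\lessapprox\varepsilon^2$.
- Every clustered iterate has $\Phi_t+|\Lambda_t|\lesssim\varepsilon^2$.
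- Every spread iterate has $r_t\lessapprox\omega^{1+\beta}$.

As $|r_{t+1}-r_t|\lessapprox\omega^{2k}$, it follows that for each fixed $c>0$ and all small $\omega$,
$$r_t\ge c\,\omega\quad\Longrightarrow\quad\eta^{t+1}\text{ is clustered}.\tag{16}$$

### B.2 Proof of Theorem 3(a)

Work on the event of Lemma 1, and let $\omega^{2k}\ge C\sqrt{u/n}$. Let $s$ be the first time, if any, with $r_s<r_0/2$. By (16), $\eta^s$ is clustered, so $\sum_{i<s}g_i\le\Lambda_0-\Lambda_s\lesssim\omega^{4k}$. Hence
$$r_0/2\le2\sum_{i<s}\sqrt{g_i}\lesssim\sqrt s\,\omega^{2k},$$
and $s\gtrsim\omega^{2-4k}$. Given $t$, take $\omega=c't^{-1/(4k-2)}$ with $c'$ small, so that $s>t$. The assumed range of $t$ ensures $\omega^{2k}\ge C\sqrt{u/n}$. Then $\mathcal E_t\gtrsim r_t\gtrsim\omega$. ∎

### B.3 Proof of Theorem 3(b)

Let $\varepsilon_1=C\sqrt{u/n}$ be the level in Lemma 1. Define $\omega$ by $\omega^{2k}=M\varepsilon_1$, where $M$ is a large constant. Let $\Omega$ be the set of samples satisfying the conclusion of Lemma 1 for $P^\omega$. It has probability at least $1/2$ under $P^\omega$. By Cauchy–Schwarz and (15), its probability under $\gamma$ is at least
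$$\tfrac14\big(1+\chi^2(P^\omega\|\gamma)\big)^{-n}\ge e^{-CM^2u}.$$

On $\Omega$, the transfer remark in Appendix C.1 shows that $\nu$ is $\varepsilon$-close to $\gamma$ with $\varepsilon=C\omega^{2k}$, where $C$ does not depend on $M$. Start EM at $\eta^\omega$. We show by induction that $\eta^t$ is clustered and that $v_t:=\sum_j\pi^t_j\langle\mu^t_j,\mathbf e_1\rangle^2>\omega^2/2$.

Suppose $\eta^t$ is clustered. Apply Lemma 4 with $P^\omega$ and $\varepsilon_1$ to $h_0$ and $h_t$, using Lemma 3(4). Since $\nu h_t\ge\nu h_0$,
$$\mathrm{KL}(P^\omega\|p_t)=P^\omega(h_0-h_t)\lesssim\varepsilon_1\varepsilon\lesssim\omega^{4k}/M.$$

We now use the polynomial test of [14, 17]. Put $\Pi(x)=\prod_j(x-\omega x_j)^2$ and let $\xi\sim\mathcal N(0,1)$. Let $\Psi$ be the polynomial with $\mathbb E\Psi(x+\sqrt{1-\omega^2}\,\xi)=\Pi(x)$. Its coefficients are bounded, and $P^\omega\Psi(z_1)=0$. Since $R_t\lesssim1$,
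$$\Big|\int\Psi(z_1)\,p_t\Big|\lesssim H(p_t,P^\omega)\lesssim\omega^{2k}/\sqrt M.$$
If $v_t\le\omega^2/2$, then (4) gives
$$\int\Psi(z_1)\,p_t=\sum_j\pi^t_j\,\mathbb E\,\Pi\big(\langle\mu^t_j,\mathbf e_1\rangle+\sqrt{\omega^2-v_t}\,\xi\big)\ge k!\,(\omega^2/2)^k.$$
Here we used that a monic polynomial of degree $k$ in $\xi$ has second moment at least $k!$. For large $M$, the two bounds are incompatible. So $v_t>\omega^2/2$, and $r_t\asymp\mathcal E_t\gtrsim\omega$. By (16), $\eta^{t+1}$ is clustered. ∎

### B.4 Proof of Theorem 3(c)

We may assume that $d$ is large. Apply Lemma 1 with $u=d$, so that $\varepsilon\asymp\sqrt{d/n}$. By (4), every iterate of the symmetric fit is a rotation of a mixture (1). For $\omega\le\omega_0$, regard $h^\omega$ as a function of one variable $y$. With $s=\omega/(1-\omega^2)$,
$$(h^\omega)'(y)=s\tanh(sy)-s\omega y.$$
Thus $|h^\omega(y)|\lesssim\omega^2(1+y^2)$ and $|(h^\omega)''|\lesssim\omega^2$. By (15) and Lemma 3(4), the derivatives of orders $0,\dots,4$ are $\lesssim\omega^4(1+|y|)^C$.

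For any orthonormal coordinates $z_1,z_2$, let $f_\alpha=h^\omega(z_1\cos\alpha+z_2\sin\alpha)$. Note that $\gamma f_\alpha$ does not depend on $\alpha$. Applying Lemma 4 to $f_\alpha/\omega^2$ and $\partial_\alpha^2f_\alpha/\omega^2$ gives
$$|\nu f_\alpha-\gamma f_\alpha|+|\partial_\alpha^2\,\nu f_\alpha|\lesssim\varepsilon\omega^4+\varepsilon^2\omega^2.\tag{17}$$
Since $\gamma f_\alpha\le0$, any iterate with $\nu h\gtrsim\varepsilon^2$ has $\omega\gtrsim\varepsilon^{1/4}$. The likelihood increases along EM, so it suffices to find a starting point with $\nu h\gtrsim\varepsilon^2$.

Rotate coordinates so that the columns of the whitened data matrix are $\sqrt n$ times the Gram–Schmidt orthonormalization of the original columns. Given the first column, the others span a uniformly random subspace of its orthogonal complement. Hence the vector $\zeta=\nu[(h^\omega)'(z_1)(z_2,\dots,z_d)]$ satisfies
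$$|\zeta|^2=\mathsf B\cdot\min_{a}\nu\big[(s\tanh(sz_1)-az_1)^2\big],\qquad\mathsf B\sim\mathrm{Beta}\big(\tfrac{d-1}2,\tfrac{n-d}2\big).$$
The minimum is $\gtrsim\omega^8$. Indeed, $s\tanh(sy)=s^2y-s^4y^3/3+O(s^6)$ on $[0,3]$. For every $a$, the function $y^3/3-ay$ is bounded away from zero on one of $[\frac12,1]$ and $[2,3]$, and both intervals have $\nu$-mass $\gtrsim1$. Also $\mathsf B\ge d/(4n)$ with probability $1-Ce^{-cd}$. On that event, $|\zeta|\gtrsim\varepsilon\omega^4$.

Fix a small $a_1>0$ and apply Lemmas 1 and 4 to the first column alone, with $u=a_1d$. With probability at least $1-e^{-a_1d}$,
$$\nu f_0\ge-C\big(\omega^8+\sqrt{a_1}\,\varepsilon\omega^4+\varepsilon^2\omega^2\big).$$
Take the second coordinate axis along $\zeta$. By (17) and Taylor's theorem, for $0\le\alpha\le1$,
$$\nu f_\alpha\ge\big(c\alpha-C\alpha^2-C\sqrt{a_1}\big)\varepsilon\omega^4-C\omega^8-C\varepsilon^2\omega^2.$$
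Choose $\alpha$ small, then $a_1$ small, and then $\omega^4=a_2\varepsilon$ with $a_2$ small. When $d/n$ is small, the right side is $\gtrsim\varepsilon^2$. ∎

## C Proofs of auxiliary results

### C.1 Proof of Lemma 1

**Transfer remark.** Suppose (C1) holds for a set $A$ and a law $P$, and $|\sqrt{P(A)}-\sqrt{P'(A)}|\le\varepsilon$. Then (C1) holds for $A$ and $P'$, with $C\varepsilon$ in place of $\varepsilon$. Indeed, $|P(A)-P'(A)|\le2\varepsilon\sqrt{P'(A)}+\varepsilon^2$, and $x\log(e/x)$ is increasing and subadditive on $[0,1]$. The hypothesis holds whenever the laws of $U^\top z$ under $P$ and $P'$ are within Hellinger distance $\varepsilon$.

**Moments and (C2).** The law $P=P^\omega$ is centered, isotropic and sub-Gaussian with a bounded constant. By [16, Theorem 4.6.1], an $s\times d$ matrix with independent rows from $P$ has its singular values in $\sqrt s\pm C(\sqrt d+x)$, with probability at least $1-2e^{-x^2}$. Together with sub-Gaussian concentration of the mean, this bounds $|\bar X|+\|S-I\|$.

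A union bound over subsets $\mathcal I$ of size $s$, and over $s$, gives
$$\sum_{i\in\mathcal I}\langle v,X_i\rangle^2\lesssim u+s\log(en/s)\qquad\text{for all unit }v,$$
with probability at least $1-e^{-u}/4$. This is (C2) for $P_n$ and indicator functions $q$. It extends to all $q$ by concavity of $w\log(e/w)$. Symmetrizing replaces $q(x)$ by $(q(x)+q(-x))/2$. Whitening changes only the constants, since $\|S^{-1}\|\le2$ and $|\bar X|^2\lesssim u/n$.

**(C1).** We use the following theorem of Li, Long and Srinivasan [13]. Let a class of sets have VC dimension $D$, and let $\alpha,\zeta,\delta\in(0,\frac12]$. If
$$n\ge C\alpha^{-2}\zeta^{-1}\big(D\log(1/\zeta)+\log(1/\delta)\big),$$
then with probability at least $1-\delta$, every set in the class satisfies $|P_n(A)-P(A)|\le\alpha(P_n(A)+P(A)+\zeta)$.

Intersections of $2m$ half-spaces have VC dimension $\lesssim d$. Apply the theorem with $\zeta=2^{-i}$, $\delta=2^{-i-2}e^{-u}$ and $\alpha_i^2=Ci2^iu/n$, for every $i\ge1$ with $\alpha_i\le1/2$. For these $i$,
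$$|P_n(A)-P(A)|\le4\alpha_i\big(P(A)+2^{-i}\big).$$
Take the largest such $i$ with $2^{-i}\ge P(A)/2$. Either $2^{-i}\asymp P(A)$ or $2^{-i}\lesssim(u/n)\log(n/u)$. This gives the inequality in (C1) for $P_n$ and all these intersections. Since $P$ is symmetric, it also holds for the symmetrized sample.

Finally, the preimage under whitening of a set in (C1) is such an intersection. With $\bar X$ and $S$ held fixed, whitening changes the means and covariances of the $m$-dimensional projected components of $P$ by $O(\sqrt{u/n})$. The projected laws are therefore within Hellinger distance $O(\sqrt{u/n})$, and the transfer remark applies. ∎

### C.2 Proof of Lemma 3

Parts (1) and (2) are immediate for $\eta^\omega$. Otherwise, let $\bar q_j$ be the responsibilities that produced $\eta$, and $\bar C_j$ their weighted covariances.

**(1)** For the shared fit, (4) shows that $\int|z|^2p=m$. For the separate fit, $\Sigma_j\preceq\bar C_j+\lambda I$ gives $\int|z|^2p\le2d$. Neither bound uses closeness.

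The lower bound on $\Sigma_j$ needs proof only for the shared fit. Let $v$ be a unit vector. By (C1), the $k$ intervals of radius $1/(4k)$ around the points $\langle v,\mu_j\rangle$ carry at most half of the law of $\langle v,z\rangle$ under $\nu$. Hence $v^\top\Sigma v\ge\nu\min_j\langle v,z-\mu_j\rangle^2\ge1/(32k^2)$.

**(2)** By (5), for every unit $v$,
$$\pi_j\big(\langle v,\mu_j\rangle^2+v^\top\bar C_jv\big)=\nu[\bar q_j\langle v,z\rangle^2]\le T^2\pi_j+2\varepsilon^2.$$
Also $\rho_j^2\le2|\mu_j|^2+2\max(1,\|\bar C_j\|)$. Thus $\pi_j\rho_j^2\le4T^2\pi_j+8\varepsilon^2$, which proves the second claim.

For the first claim, we may now assume $1\le|\mu_j|\le3T$. Put $Y=\langle z,\mu_j\rangle/|\mu_j|$ and $y=|\mu_j|-1$. By (5) and (C1),
$$\pi_j=\nu[\bar q_j(Y-y)]\le T\nu(Y>y)+2\varepsilon^2\lessapprox e^{-y^2/2}+\varepsilon^2\lessapprox\phi(\mu_j)+\varepsilon^2.$$

**(3)** Some component has weight at least $1/k$, and by (1) its parameters are bounded. Hence $ce^{-C|z|^2}\le p\le C$, which gives the bounds on $h$ and $q_j$. Treating separately the case $|y_j|^2\le4C|z|^2$ and its complement gives $q_j|y_j|^l\lesssim(1+|z|)^l$.

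Since $|\nabla^lN_j|\lesssim(1+|y_j|)^lN_j$, we obtain $|\nabla^lp|/p\lesssim(1+|z|)^l$. Each derivative of $\log p$ of order $l$ is a linear combination of products of such ratios, with total order $l$. This gives the bound on $\nabla^lh$.

**(4)** The quadratic $\log(N_j/\phi)$ has gradient $O(R(1+|z|))$ and Hessian $O(R^2)$. So $|\nabla^le^h|\lesssim R^l(1+|z|)^le^h$, and hence $|\nabla^lh|\lesssim R^l(1+|z|)^l$ for $l\ge1$.

Let $h_*$ be the Taylor polynomial of $h$ at $0$ of degree $8k-1$. Then $h-h_*$ and its derivatives up to order $m+2$ are $O(R^{8k}(1+|z|)^C)$. On the unit ball $h$ is bounded, so $\int_{|z|\le1}h^2\lesssim\gamma[e^h-1-h]=F$. All norms on polynomials of bounded degree are equivalent. The coefficients of $h_*$ are therefore $O(\sqrt F+R^{8k})$. ∎

### C.3 Proof of Lemma 4

Take a smooth $\chi\ge0$, supported in $(-1,1)^m$, with $\sum_{x\in\mathbb Z^m}\chi(\cdot-x)=1$. Put $f_x=f\chi(\cdot-x)$. The terms with $|x|_\infty>T+1$ are supported in $\{|z|_\infty>T\}$. By (5) and the sub-Gaussian tails of $P$, they contribute $O(\varepsilon^2)$ in total.

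For the other terms, the fundamental theorem of calculus in each variable gives
$$(\nu-P)f_x=\int_{B_x}\partial_1\cdots\partial_mf_x(y)\;(\nu-P)\{z\in B_x:z\ge y\}\,dy,$$
where $z\ge y$ is meant coordinatewise. Applying (C1) to these boxes proves (6).

The last assertion follows from $P(B_x)\lesssim e^{-c|x|^2}$ and $\varepsilon T^C\lesssim1$. ∎

### C.4 Proof of Lemma 5

We make quantitative, uniformly in the weights, the variance shift and sign-change argument of Zhang and Zhang [20], which builds on Kalai, Moitra and Valiant [12]. We use two known facts.

- **Sign changes** [12, Proposition 7]. A nontrivial linear combination of $L$ univariate Gaussian densities with distinct variances has at most $2(L-1)$ zeros. A bound on the number of sign changes passes to pointwise limits. So any linear combination of $L$ Gaussian densities has at most $2(L-1)$ sign changes.
- **Curve selection** [3, Proposition 8.1.13]. If $x$ is in the closure of a semialgebraic set, there is a real analytic curve on $(-1,1)$ that equals $x$ at $0$ and lies in the set on $(0,1)$.

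For weights $\pi_j\ge0$ and real numbers $a_j,b_j$, define $c_l$ by
$$\sum_j\pi_je^{a_jt+b_jt^2/2}=\sum_{l\ge0}c_l\frac{t^l}{l!}.$$
Put $\varrho_j=|a_j|+|b_j|^{1/2}$, ordered so that $\varrho_1\ge\dots\ge\varrho_k$. Let $\delta=\max_{1\le l\le2k}|c_l|$.

**Step 1: the outermost component.** We claim that for every $k\ge1$, if $\varrho_1>0$, then
$$\pi_1\lesssim\max_{1\le l\le2k}|c_l|/\varrho_1^l.\tag{18}$$
By homogeneity, assume $\sum_j\pi_j=1$ and $\varrho_1=1$. These parameters form a compact semialgebraic set. If (18) fails, apply curve selection to the pairs (parameter, $\upsilon$) with $\delta<\upsilon\pi_1$, at a limit point with $\upsilon=0$. We obtain an analytic curve of parameters with $\pi_1(s)>0$ and $\delta(s)=o(\pi_1(s))$ as $s\downarrow0$. Consider the difference of densities
$$f_s=\sum_j\pi_j(s)\,\mathcal N\big(a_j(s),2+b_j(s)\big)-\mathcal N(0,2).$$
Its Taylor coefficients in $s$ are sums of polynomials times Gaussian densities.

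Let $\mathcal J$ be the set of $j$ with $(a_j(0),b_j(0))=(a_1(0),b_1(0))$. Write $\sum_{j\in\mathcal J}\pi_j(s)=ws^i+O(s^{i+1})$, with $w>0$. By positivity, every $\pi_j(s)$ with $j\in\mathcal J$ is $O(s^i)$. Since $(a_1(0),b_1(0))\ne(0,0)$, the coefficient of $s^i$ in $f_s$ is $w\,\mathcal N(a_1(0),2+b_1(0))$ plus polynomial multiples of other Gaussian densities. Distinct Gaussian densities are linearly independent over the polynomials, so this coefficient is nonzero.

Thus $s^{-i'}f_s\to f_*\ne0$ for some $i'\le i$. The Taylor remainder has uniform Gaussian decay, so the convergence holds both pointwise and for all moments. We have
$$\int e^{tx}f_s(x)\,dx=e^{t^2}\sum_{l\ge1}c_l(s)\frac{t^l}{l!},$$
and $\delta(s)=o(s^i)$. Hence the moments of $f_*$ of orders $0,\dots,2k$ vanish.

On the other hand, $f_*$ has at most $2k$ sign changes, because each $f_s$ does. So some nonzero polynomial of degree at most $2k$ has a nonnegative product with $f_*$. That product has a positive integral, which is a contradiction. This proves (18).

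**Step 2: the other components.** Suppose $0<\varrho_1\le1$. By (18), $\pi_1\varrho_1^{2k-2}\lesssim\delta/\varrho_1^2$. For $j\ge2$ with $\varrho_j>0$, apply (18) to components $j,\dots,k$ alone. Only orders $l\le2k-2$ occur, and the corresponding coefficients are $O(\delta+\sum_{i<j}\pi_i\varrho_i^l)$. Since $\varrho_j\le\varrho_i\le1$ for $i<j$,
$$\pi_j\varrho_j^{2k-2}\lesssim\delta+\sum_{i<j}\pi_i\varrho_i^{2k-2}.$$
Induction gives $\varrho_1^2\sum_j\pi_j\varrho_j^{2k-2}\lesssim\delta$. For general $\varrho_1$, divide each $a_j$ by $1+\varrho_1$ and each $b_j$ by $(1+\varrho_1)^2$. For probability weights, Jensen's inequality then gives
$$\varrho_1^2\Big(\sum_j\pi_j\varrho_j^2\Big)^{k-1}\lesssim(1+\varrho_1)^{2k}\delta.\tag{19}$$

**Step 3: projection.** The quartic form $\langle v,\mu_j\rangle^4+(v^\top(\Sigma_j-I)v)^2$ has maximum $\asymp\rho_j^4$ on the unit sphere. Normalize the nonzero forms to have maximum $1$. By compactness, their product has maximum at least $c$. So there is a unit vector $v$ such that $a_j=\langle v,\mu_j\rangle$ and $b_j=v^\top(\Sigma_j-I)v$ satisfy $\varrho_j\asymp\rho_j$ for all $j$.

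For this choice and $l\ge1$, we have $c_l=\int\mathrm{He}_l(\langle v,z\rangle)(p-\phi)$. Cauchy–Schwarz gives $\delta\lesssim(1+R)^{2k}H(p,\phi)$. Combining this with (19) proves the lemma. ∎
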